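# Minimal genus and symplectic surfaces in rational and ruled 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimal genus of every class of non-negative square in every rational or irrational ruled 4-manifold. Each class of positive square is represented by a connected symplectic surface, even when its expected dimension is negative, so its minimal genus equals its symplectic genus. For a given symplectic form we also determine exactly which classes of positive square have connected symplectic representatives. In particular, every integral symplectic class on such a manifold is Poincaré dual to a connected symplectic surface. The surfaces are assembled from cobordisms between Coxeter braids, and are closed up by a fixed point theorem for partitions.

## §1. Introduction

Let $M$ be a smooth, closed, oriented 4-manifold. The minimal genus $m(e)$ of a class $e\in H_2(M;\mathbf Z)$ is the least genus of a connected embedded surface representing it. When $M$ admits symplectic forms, B.-H. Li and T.-J. Li [LiL] defined the symplectic genus $\eta(e)$. It is the maximum of $(e\cdot e+K_\omega\cdot e)/2+1$ over the symplectic forms $\omega$ with $\omega(e)>0$. They showed that $\eta(e)\le m(e)$, with equality if $e$ is represented by a connected symplectic surface. They speculated that equality holds for most classes of positive square when $b^+=1$.

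The principal examples are the rational and irrational ruled manifolds, that is, $CP^2$, the $S^2$-bundles over surfaces, and their blow-ups. For these, equality is proved in [LiL] when $e\cdot e\ge\eta(e)-1$. This is the range in which Taubes' theory produces a curve. B.-H. Li [Li] settled the classes of non-negative square in $CP^2\#n\overline{CP}^2$ for $n\le9$, and obtained further results when the multiplicities after the ninth are at most 2. The survey [DL, §3] describes these results and the partial results for ruled manifolds. Biran's gluing method [Bi] applies to classes of special arithmetic form. We remove all of these restrictions.

**Theorem A.** *Let $M$ be a rational or irrational ruled 4-manifold and $e$ a non-zero class with $e\cdot e\ge0$. If $e\cdot e>0$ or $e$ is primitive, then $e$ is represented by a connected embedded surface which is symplectic for some symplectic form, and $m(e)=\eta(e)$. In all cases $m(e)=\max(\eta(e),0)$.*

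The answer is explicit. By [LiL, Lemma 3.4], on a non-minimal $M$ an algorithm carries $e$ by a diffeomorphism to a *reduced* class. On $CP^2\#n\overline{CP}^2$ this means $e=dH-\sum m_iE_i$ with $m_1\ge m_2\ge\dots\ge0$ and $d\ge m_1+m_2+m_3$. For $e\cdot e>0$ we then get
$$m(e)=\binom{d-1}2-\sum\binom{m_i}2 .$$
On $(\Sigma_g\times S^2)\#n\overline{CP}^2$, with section $U$ and fiber $F$, it means $e=aU+bF-\sum m_iE_i$ with $0\le m_i\le a$. For $e\cdot e>0$ we then get
$$m(e)=(a-1)(b-1)+ag-\sum\binom{m_i}2 .$$
For example, $70H-24E_1-23E_2-\dots-2E_{23}$ has square 1 and minimal genus 46, although its expected complex dimension is $-44$.

The symplectic form can also be prescribed.

**Theorem B.** *Let $(M,\omega)$ be a rational or irrational ruled symplectic 4-manifold. A class $e$ of positive square is represented by a connected embedded $\omega$-symplectic surface if and only if $\omega(e)>0$ and $e\cdot E\ge0$ for every class $E$ of an $\omega$-symplectic sphere of square $-1$. In particular, if $[\omega]$ is integral, its Poincaré dual is so represented.*

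Thus Donaldson's theorem [D] holds on these manifolds without passing to a multiple of $[\omega]$.

Both theorems come from a local construction, which uses no gauge theory and is valid in any symplectic 4-manifold.

**Theorem C.** *Let $T$ be a connected symplectic surface of positive genus in a symplectic 4-manifold, with $T\cdot T\ge0$. Let $V$ be a symplectic surface, possibly empty, meeting $T$ transversally and positively. Let $a,m_1,\dots,m_n$ be positive integers with*
$$m_i\le a,\qquad \sum m_i^2\le a^2\,T\cdot T+2a\,T\cdot V .$$
*Then $a[T]+[V]-\sum m_iE_i$ is represented by an embedded symplectic surface in a small blow-up at $n$ points.*

The surface has $a$ sheets near $T$. Over circles parallel to a non-separating curve of $T$, the sheets form closed braids indexed by partitions. Passing a $c$-fold point changes the partition by an order-preserving operation which lowers its size by exactly $c^2$. To close the surface up we need a partition that returns to itself, and monotonicity provides one.

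Several ingredients have earlier sources. The operation on partitions is a half-integer variant of the reduction of Dumnicki and Jarnicki [DJ], and the fixed point argument is in the spirit of Tarski's theorem. The braids are the Coxeter braids of Oblomkov and Rozansky [OR], described by paths as in the work of Galashin and Lam [GL]. Wrapping a sheared triangle around a handle is suggested by the ball embeddings of Latschev, McDuff and Schlenk [LMS]. We do not treat classes of negative square, or the speculation of [LiL] for other manifolds with $b^+=1$.

**Convention.** Surfaces in closed manifolds are closed and oriented, and may be disconnected. An *ordinary $c$-fold point* is modelled on $c$ distinct complex lines through the origin in Darboux coordinates. For $c=1$ it is a marked smooth point.

In §2 we prove the fixed point theorem, and in §3 a multiplication rule for Coxeter braids. In §4 this rule is turned into cobordisms. Theorem C is proved in §5, and Theorems A and B in §6.

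## §2. A fixed point theorem for partitions

We write partitions increasingly, $\lambda_1\le\dots\le\lambda_\ell$. The sum of the parts is $|\lambda|$, and $\lambda\cup\kappa$ is the union of the multisets of parts. To compare partitions we align their largest parts and pad with zeros, so that $\lambda_i$ has *position* $i-\ell$. We write $\lambda\subset\kappa$ if $\lambda\le\kappa$ in every position. This is inclusion of Young diagrams. Put
$$n_j(\lambda)=\#\{i:\lambda_i<2j\}+\tfrac12\#\{i:\lambda_i=2j\}.$$

A partition is *sparse* if consecutive parts differ by at least 2, and by exactly 2 only when they are odd. Equivalently, each set $\{2j-2,2j-1,2j\}$ contains at most one part. This is the Göllnitz–Gordon condition.

**Lemma 2.1.** *Let $\mu$ be sparse with $k$ parts, all less than $2c$. There is a unique sparse partition $\mu^*$ with parts less than $2c$ such that $n_j(\mu)+n_j(\mu^*)=j$ for $0\le j\le c$. It has $c-k$ parts, and $|\mu|+|\mu^*|=c^2$.*

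*Proof.* Such partitions correspond bijectively to the sequences $0=n_0,\dots,n_c$ with increments in $\{0,\frac12,1\}$, with $n_c$ an integer, and with no two consecutive non-integers. These conditions are preserved by $n_j\mapsto j-n_j$. The number of parts is $n_c$, and the size is $(2c+1)n_c-2\sum_{j=1}^c n_j$. The two sizes therefore add up to $(2c+1)c-c(c+1)=c^2$. ∎

**Definition 2.2.** Suppose $\lambda$ has at least $c$ parts, and its parts less than $2c$ form a sparse partition $\mu=(\lambda_1,\dots,\lambda_k)$. Let $\nu=\mu^*$ and
$$d_i=\lambda_i-\nu_{c+1-i},\qquad k<i\le c .$$
Then $d_i\ge1$ and $d_{i+1}\ge d_i+2$. A *run* is a maximal interval of $l\ge2$ indices on which $d_i$ is even and increases by 2 at each step. To *smooth* an interval of $l$ terms is to subtract 1 from its first $\lfloor l/2\rfloor$ terms and add 1 to its last $\lfloor l/2\rfloor$ terms. The partition $R_c\lambda$ consists of the $d_i$, with every run smoothed, together with the $\lambda_i$ for $i>c$.

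On a run, $\lambda_i$ is constant and $\nu_{c+1-i}$ decreases by 2 at each step. Since $\nu$ is sparse, both are odd there.

**Lemma 2.3.**

1. *$|R_c\lambda|=|\lambda|-c^2$ and $R_c\lambda\subset\lambda$. The smoothed $d_i$ form a sparse partition, and the smoothed $d_i$ can equal $\lambda_i$ only if $\lambda_i$ is odd.*
2. *If $\lambda\subset\kappa$, then $R_c\lambda\subset R_c\kappa$ whenever both are defined.*

*Proof.* Part 1 follows from Lemma 2.1 and the definition. For part 2, put
$$y_j=c-j+\tfrac12-(\ell-n_j(\lambda)),\qquad 0\le j<c .$$
The number $\ell-n_j(\lambda)$ counts the parts above $2j$, with parts equal to $2j$ counted one half. So $y_j$ does not increase when $\lambda$ grows. Subtraction takes place in those positions $x<y_0$ where the part is at least $2c$, and the amount subtracted is
$$-1+\sum_j\bigl(1+\operatorname{sign}(y_j-x)\bigr).$$
Let $d(x)$ be the resulting difference, extended by $-\infty$ to the left of this range and by $+\infty$ to the right. Then $d(x)-2x$ is non-decreasing both in $x$ and in $\lambda$.

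For $v\in\mathbf Z$ let $b_v$ be the last $x$ with $d(x)-2x\le v$. For each even $v$, smoothing replaces $b_{v-1}$ and $b_v$ by the floor and ceiling of their mean. Hence smoothing preserves order. Finally, the part of $R_c\lambda$ in position $x$ is the minimum of the smoothed $d(x)$ and the part of $\lambda$ there, with $-\infty$ read as 0. The lemma follows. ∎

Fix integers $a\ge q\ge1$ and $B\in\{2a,2a+1\}$. Let $\mathcal P$ be the set of partitions such that all parts are at most $B$, no even part less than $2a$ is repeated, and the parts less than $2q$ form a sparse partition.

**Proposition 2.4.** *Let $1\le c_1,\dots,c_n\le q$. Let $\Phi$ be a partition of $\sum c_i^2$ whose parts lie in $[2q,B]$, and whose parts less than $2a$ are odd. Then there is $\lambda\in\mathcal P$ such that the partitions*
$$\lambda^{(0)}=\lambda\cup\Phi,\qquad\lambda^{(i)}=R_{c_i}\lambda^{(i-1)}$$
*are defined, lie in $\mathcal P$, and satisfy $\lambda^{(n)}=\lambda$.*

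*Proof.* Union with $\Phi$ preserves $\mathcal P$, and by Lemma 2.3(1) so does $R_c$ for $c\le q$. If $|\lambda|\ge qB$, every intermediate partition has at least $q$ parts. So $\Psi(\lambda)=\lambda^{(n)}$ is defined on the non-empty set $\{\lambda\in\mathcal P:|\lambda|\ge qB\}$, and it preserves size and inclusion. There are finitely many partitions of each size, so $\Psi$ has a periodic orbit.

The set $\mathcal P$ is closed under positionwise maxima. Indeed, suppose two adjacent parts of a maximum violate a condition. Then so do the corresponding parts of a partition attaining the left one.

Let $\lambda$ be the maximum of the periodic orbit. Then $\Psi(\lambda)$ contains every member of the orbit, so it contains $\lambda$. The sizes agree, so $\Psi(\lambda)=\lambda$. ∎

## §3. Products of Coxeter braids

Consider the braid group of an annulus on $b$ strands, numbered outward. Let $\sigma_i$ be the positive half twist of strands $i$ and $i+1$, and let $\tau_i$ take strand $i$ once around the annulus. The $\sigma_i$ satisfy the braid relations, the $\tau_i$ commute with one another, and
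$$\sigma_i\tau_i\sigma_i=\tau_{i+1},\qquad \sigma_i\tau_j=\tau_j\sigma_i\quad(j\ne i,i+1).$$
The product $\tau_1\cdots\tau_b$ is central. When the annulus is filled in to a disc, $\tau_1$ becomes trivial and $\tau_1\cdots\tau_c$ becomes the full twist on the first $c$ strands.

A *Coxeter word* is a word in the $\tau_i^{\pm1}$ and $\sigma_i^{\pm1}$ in which each $\sigma_i$ occurs at most once. Let $\epsilon_i\in\{0,\pm1\}$ be the exponent of $\sigma_i$, with $\epsilon_b=0$, and let $k_i$ be the total exponent of $\tau_i$. The *profile* of the word is the sequence
$$P_i=2(k_1+\dots+k_i)-\epsilon_i,\qquad1\le i\le b .$$
Every integer sequence with even last term is a profile. Inverting a word changes the sign of its profile.

Write $W\approx W'$ if $W$ and $W'$ are conjugate by a word in the $\tau_i,\sigma_i$ with $i\ge2$. Conjugation by $\tau_1$ is of this form, because $\tau_1\cdots\tau_b$ is central.

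**Lemma 3.1.** *Coxeter words with the same profile are equivalent under $\approx$.*

*Proof.* Using $\sigma_i^{-1}=\tau_i\sigma_i\tau_{i+1}^{-1}$, we may assume all $\epsilon_i\ge0$. The profile then determines the exponents. Moving letters other than $\sigma_1$ cyclically gives $W\approx\sigma_1^{\epsilon_1}\tau_1^{k_1}W_1$, where $W_1$ is a Coxeter word on strands $2,\dots,b$. Apply induction to $W_1$. The conjugating elements involve only strands $3,\dots,b$, so they commute with $\sigma_1$ and $\tau_1$. ∎

**Proposition 3.2.** *Let $P'$ and $P''$ be profiles of length $b$. Choose disjoint intervals of indices, on each of which both $P'$ and $P''$ are arithmetic progressions of odd numbers. Let $P$ be obtained from $P'+P''$ by smoothing these intervals. Then there are Coxeter words $W',W'',W$ with profiles $P',P'',P$ such that $W'W''\approx W$.*

*Proof.* We first establish an identity. Let $\pi=\tau_1\sigma_1\cdots\sigma_l$, so that $\pi\sigma_i=\sigma_{i+1}\pi$ for $i<l$. Let $X$ be a word on the strands $\ge l+1$, and set
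$$G=\pi^2X\quad(l\text{ odd}),\qquad G=\pi X\pi\quad(l\text{ even}).$$
We claim that $G$ is conjugate, by a word in $\sigma_2,\dots,\sigma_l$, to
$$\begin{aligned}&\sigma_1^{-1}\cdots\sigma_{u-1}^{-1}\,\tau_u\tau_{u+1}\,\sigma_{u+1}\cdots\sigma_lX&&(l=2u-1),\\&\sigma_1^{-1}\cdots\sigma_u^{-1}\,\tau_{u+1}\,\sigma_{u+1}\cdots\sigma_lX\,\tau_{u+1}&&(l=2u).\end{aligned}\tag{3.1}$$

This is immediate for $l=0,1$. For $l\ge2$, write $\pi=\sigma_1^{-1}\bar\pi\sigma_l$ with $\bar\pi=\tau_2\sigma_2\cdots\sigma_{l-1}$, and let $j$ be the largest even number $\le l$. We have $\sigma_{i+2}G=G\sigma_i$ for $2\le i\le j-2$. So conjugation by $\sigma_2\sigma_4\cdots\sigma_j$ carries $G$ to $\sigma_2G\sigma_j^{-1}$. This equals
$$\begin{aligned}(\pi\sigma_l^{-1})(\sigma_1\pi)X&=\sigma_1^{-1}\,\bar\pi^2(\sigma_lX)&&(l\text{ odd}),\\ \pi X(\sigma_1\pi\sigma_l^{-1})&=\sigma_1^{-1}\,\bar\pi(\sigma_lX)\bar\pi&&(l\text{ even}).\end{aligned}$$
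The claim follows by induction applied to $\bar\pi$, since the further conjugations commute with $\sigma_1$.

Now we prove the proposition by induction on $b$, the case $b=1$ being trivial. Any unchosen index at which both profiles are odd may be added as an interval of length one.

Suppose the index 1 lies in no interval. Take $W'=\tau_1^{p'}\sigma_1^{\epsilon'}X'$ and $W''=X''\sigma_1^{\epsilon''}\tau_1^{p''}$, with $X',X''$ on the strands $\ge2$. At most one of $\epsilon',\epsilon''$ is non-zero, so it suffices to apply the inductive hypothesis to $X'X''$.

Otherwise let $\{1,\dots,l\}$ be the first interval, and put $Z=\tau_1\cdots\tau_{l+1}$. A word with profile $P'$ can be formed by multiplying, in any order, $\pi$, a monomial $Y'$ in $\tau_1$ and $Z$, and a Coxeter word $X'$ on the strands $\ge l+1$. The same holds for $P''$. We choose the orders as follows:
$$\begin{aligned}W'W''&=(Y'\pi X')(X''\pi Y'')&&(l\text{ even}),\\ W'W''&=(X'Y'\pi)(\pi Y''X'')\approx Y'\pi^2Y''X''X'&&(l\text{ odd}).\end{aligned}$$
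By induction we can choose $X'$ and $X''$ so that their product, in the order shown, is conjugate to a Coxeter word $X$ of the required profile, by an element on the strands $\ge l+2$. That element commutes with $\pi,Y',Y''$.

Now $Z$ commutes with $\tau_1,\sigma_1,\dots,\sigma_l$, and $\tau_1$ commutes with $X,\sigma_2,\dots,\sigma_l$. So the product is $G$ multiplied on each side by a monomial in $\tau_1$ and $Z$, and we may replace $G$ by (3.1). The result is a Coxeter word. On the interval, the two copies of $\pi$ contributed $2,\dots,2$ to $P'+P''$. The word (3.1) contributes $1,\dots,1,3,\dots,3$, with a single 2 in the middle if $l$ is odd. This is the required smoothing. ∎

## §4. Cobordisms between closed braids

Let $A=[0,1]\times\mathbf R/\mathbf Z$ have coordinates $(r,\varphi)$. Let $D$ be a disc with complex coordinate $y$ and polar coordinates $(\rho,\theta)$, where $\theta\in\mathbf R/\mathbf Z$. A link in $S^1\times D$ is a *$\varphi$-braid* if $\varphi$ increases along it. It is a *$\theta$-braid* if it avoids $\rho=0$ and $\theta$ is monotone along it.

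A cobordism *from $L$ to $L'$* is an oriented surface in $A\times D$ with $L$ at $r=1$ and $L'$ at $r=0$. We use two kinds.

- A *braided cobordism* is a positively branched covering of $A$, embedded except for ordinary multiple points at which it is unbranched.
- A *layer* is an embedded cobordism whose projection to $D$ is an orientation-preserving immersion, and which is an unbranched covering of $A$ near its two ends. It may have *poles*. These are boundary circles $\{z\}\times\partial D$ near which it coincides with $\{z\}\times D$. The points $z$ of one layer must lie on one circle $r=\text{const}$.

A cobordism is *admissible* if it is a concatenation of these, with a braided cobordism on each side of every layer.

**Lemma 4.1.** *Give $A\times D$ a product symplectic form, and let $\Sigma$ be admissible. For small $\varepsilon$ there is a diffeomorphism $\psi_\varepsilon$ of $A$ such that the image of $\Sigma$ under $(z,y)\mapsto(\psi_\varepsilon(z),\varepsilon y)$ is symplectic. It is supported near the layers and fixes the poles.*

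*Proof.* Let $\psi_\varepsilon$ contract each layer in the $r$ direction by the factor $\varepsilon^3$, fixing the circle of poles. Cut it off in thin collars on which both projections of $\Sigma$ preserve orientation. On a layer, the form of $D$ contributes a positive term of order $\varepsilon^2$, and the form of $A$ contributes $O(\varepsilon^3)$. On the collars both terms are positive. Near a branch point both are non-negative and their sum is positive. Elsewhere the form of $A$ dominates. ∎

We construct layers as movies, with $r$ decreasing. A movie is a layer if the projection of the link to $D$ remains immersed and moves strictly to its left. Two kinds of critical moments are allowed, since at each the surface is a graph over $D$:

- the birth of a small clockwise circle;
- a saddle, where two oppositely oriented arcs with the same value of $\varphi$ meet head on.

Consider an isotopy of counterclockwise $\theta$-braids outside a torus $\rho=\rho_0$. It becomes such a movie when combined with a sufficiently fast contraction toward the torus. The same holds for clockwise $\theta$-braids inside the torus.

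**Links from paths.** Let $\Gamma$ be a path in the $(x,h)$-plane between two points of $\mathbf Z^2$. The lattice points on $\Gamma$ cut it into *pieces*. Map $\Gamma$ to $S^1\times D$ by $\theta=x$ and $\varphi=h$, with $\rho>0$ strictly increasing along the path. Shorten each piece slightly, and close it up by a nearly radial segment near $\theta=\varphi=0$. Call the resulting link $L(\Gamma)$. If $x$ or $h$ is monotone along $\Gamma$, we tilt the closing segments so that it remains monotone.

**Lemma 4.2.** *Let $\Gamma$ be a graph $x=X(h)$, $0\le h\le b$, with $X(0)=0$. Then the $\varphi$-braid $L(\Gamma)$ is the closure of a Coxeter word with profile $P_j=\lfloor X(j)\rfloor+\lceil X(j)\rceil$. The same holds with the roles of $(x,\theta)$ and $(h,\varphi)$ exchanged.*

*Proof.* This is the correspondence of [GL]. Deform $\Gamma$, without crossing lattice points, until $X(j)=K_j-\epsilon_j\delta$, with $K_j\in\mathbf Z$, $\epsilon_j\in\{0,1\}$ and $\delta$ small. Strand $j$ then makes $K_j-K_{j-1}$ turns. Afterwards, the closing segment passes strand $j$ in a positive crossing if $\epsilon_j=1$, and does not pass it if $\epsilon_j=0$. ∎

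Since $\tau_1$ is trivial in the disc, the closed $\varphi$-braid in $S^1\times D$ does not change when the starting point of $\Gamma$ is moved horizontally by an integer. We also obtain two braided cobordisms.

(a) Replacing $X(h)$ by $X(h)+\max(c-h,0)$ removes a full twist on the first $c$ strands. This is realized by an unbranched cobordism with one ordinary $c$-fold point.

(b) Raising $P_j$ by one, for $j<b$, multiplies a suitable Coxeter word by $\sigma_j^{-1}$. This is realized by a cobordism with one branch point, joining strands $j$ and $j+1$.

Let $\lambda$ have parts at most $2b$, with no even part less than $2b$ repeated. Let $\lambda_1,\dots,\lambda_p$ be its parts less than $2b$. Define $\Gamma(\lambda)$ to be the path through
$$(0,0),\ (1,\lambda_1/2),\ \dots,\ (p,\lambda_p/2),\ (p+1,b).$$
Its horizontal segments lie at non-integral heights, and we perturb them to have positive slope. Then $L_b(\lambda)=L(\Gamma(\lambda))$ is both a $\varphi$-braid and a $\theta$-braid. Its $\theta$-profile is $(\lambda_1,\dots,\lambda_p,2b)$. Its $\varphi$-profile has $P_j=1+2n_j(\lambda)$ for $j<b$, and $P_b=2p+2$. Thus adjoining a part $2j-1$ multiplies the $\varphi$-braid by $\tau_j$, and lowering parts less than $2b$ is realized by (b).

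We need a small extension of Definition 2.2. If $\lambda$ has exactly $c-1$ parts and $\nu_1=1$, define $R_c\lambda$ by the same rule with the index $i=c$ omitted. We call this the *short case*.

**Proposition 4.3.** *Let $\lambda$ be as above, let $c\le b$, and suppose $R_c\lambda$ is defined. There is an admissible cobordism from $L_b(\lambda)$ to $L_b(R_c\lambda)$ with one ordinary $c$-fold point. It has one pole for each part equal to $2b$ among the first $c$ parts of $\lambda$.*

*Proof.* We use the notation $k,\nu$ of Definition 2.2. Parts equal to $2b$ beyond the $c$-th play no role, so we discard them. Let $\ell$ be the number of remaining parts.

*Step 1.* Apply (a) to $\Gamma(\lambda)$. We may suppose that $\Gamma(\lambda)$ crosses height $j$ at $\frac12+n_j(\lambda)$. For $0<j<c$ the sheared path then crosses height $j$ at
$$\tfrac12+n_j(\lambda)+c-j=c+\tfrac12-n_j(\nu).$$
By Lemma 4.2 we may replace it by the following path $\Gamma^-$. The *lower branch* starts at $(c+1,0)$ and runs up and to the left through the points $(c+1-i,\nu_i/2)$. It ends at a *tip* in the strip $k<x<k+1$. The *upper branch* runs from the tip to the vertex of $\Gamma(\lambda)$ with $x=k+1$, and then follows $\Gamma(\lambda)$. In the short case we omit $\nu_1$ and start at $(c,0)$.

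*Step 2.* Let $\rho_0$ be the radius of the tip. The link $L(\Gamma^-)$ crosses the torus $\rho=\rho_0$ twice: at the tip, and on the closing segment of the piece containing the tip. Tilt this segment so that the link runs counterclockwise outside the torus and clockwise inside it. The projection to $D$ then makes a U-turn to the left at both crossings.

Add to each branch the same arc between $(k,0)$ and the tip. The two branches now define $\theta$-braids, one outside the torus and one inside. We recover $L(\Gamma^-)$ by deleting the two copies of this arc and joining the ends across the torus. Let $S$ be the sector of $D$ over which the arcs are deleted.

Number the strands of both braids by their distance from the torus. By Lemma 4.2 the outer braid has profile $(\lambda_{k+1},\dots,\lambda_p,2b)$. The inner braid, read in its own direction, has profile $(-\nu_{c-k},\dots,-\nu_1,0)$, with $\nu_1$ omitted in the short case.

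*Step 3.* We now begin a layer. For each part equal to $2b$, let a counterclockwise circle with constant $\varphi$ enter from $\partial D$. These are the poles, and they may enter simultaneously at distinct values of $\varphi$. Next let clockwise circles with constant $\varphi$ be born at the center of $D$, until the two braids have equally many strands. The profiles become
$$P'=(\lambda_{k+1},\dots,\lambda_\ell,2b),\qquad P''=(-\nu_{c-k},\dots,-\nu_1,0,\dots,0).$$
Apply Proposition 3.2, taking the runs as the intervals. It gives words $W'$ and $W''$ whose product is conjugate to a Coxeter word with profile $(R_c\lambda,2b)$.

By Lemma 3.1, our two braids differ from $W'$ and $W''$ by conjugations which do not involve the first strand. These can be performed by isotopies in $S$, where the first strand is absent. So we may assume that, read from a ray in $S$, the braids are $W'$ and $W''$, and that all strands have $\varphi=0$ on this ray. During these isotopies we contract both braids toward the torus and let the two U-turns move slowly to their left.

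*Step 4.* On this ray, join the second outer strand to the second inner strand by a saddle, and let the two new U-turns recede from the ray. Do the same for the third strands, and so on.

The link now runs counterclockwise around the arc of the circle $\rho=\rho_0$ which lies outside $S$. It reads $W'$ along one side of the arc and $W''$ along the other; the two deleted arcs cancel in this product. So in polar coordinates on a disc neighborhood of the arc, it is the closed $\theta$-braid $W'W''$. An isotopy of $\theta$-braids, combined with a contraction, takes it to $L_b(R_c\lambda)$ in these coordinates. This ends the layer. An isotopy of $\varphi$-braids restores the original coordinates. ∎

**Remark 4.4.** Strands with the same number in the outer, inner and final $\theta$-braids lie in the same component of the layer. Indeed, the saddles join strands with equal numbers, and the conjugations in §3 use $\sigma_i$ only when $P'_i$ or $P''_i$ is odd. In particular, the piece containing the tip is joined to the first piece of $\Gamma(R_c\lambda)$.

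## §5. Symplectic surfaces with multiple points

We treat two situations together. In both, $s=T\cdot T\ge0$, $N=T\cdot V$, and $a$ is a positive integer.

**(I)** $T$ and $V$ are as in Theorem C. Put $Q=sa^2+2aN$.

**(II)** $V$ and $W$ are smooth rational curves in a Kähler surface, meeting transversally at two points, with $V\cdot V\ge0$. The torus $T$ is a symplectic smoothing of $V\cup W$. Then $N=V\cdot V+2$, and we put
$$Q=(a[T]+[V])^2=sa^2+2aN+N-2 .$$

**Proposition 5.1.** *Let $a\ge m_1\ge m_2\ge\dots\ge1$ be integers with $\sum m_i^2=Q$.*

1. *The class $a[T]+[V]$ is represented by a symplectic surface which is embedded except for ordinary points of multiplicities $m_i$.*
2. *Assume in case (I) that each component of $V$ has square zero. Then, after blowing up all these points, each component of the proper transform has square zero.*

*Proof.* *Step 1: the partitions.* Since $Q\ge sa^2$, there are at least $s$ multiplicities. Put $q=m_s$, or $q=a$ if $s=0$. Write the remaining multiplicities as $c_i=m_{s+i}$ for $1\le i\le n$. Let
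$$\Phi_0=\bigcup_{i\le s}\{2m_i+1,2m_i+3,\dots,2a-1\}.$$
In case (I), let $B=2a$ and form $\Phi$ by adjoining $N$ parts $2a$ to $\Phi_0$. In case (II), let $B=2a+1$ and adjoin two parts $2a$ and $N-2$ parts $2a+1$. In both cases $|\Phi|=\sum c_i^2$.

Take $\lambda$ from Proposition 2.4. Let $\kappa$ consist of its parts less than $2a$, and let $w$ be the number of its other parts. Since $\lambda\subset\lambda^{(i)}$, the $w$ largest parts of each $\lambda^{(i)}$ are at least $2a$. Delete them, and call what remains $\alpha^i$. Then $\alpha^n=\kappa$, and $\alpha^0$ consists of $\kappa\cup\Phi_0$ and $N$ parts which are at least $2a$.

*Step 2: case (I).* The deleted parts remain equal to $2a$ throughout. By Lemma 2.3(1), nothing is ever subtracted from them, so $\alpha^i=R_{c_i}\alpha^{i-1}$.

Start with $L_a(\kappa)$ multiplied by $s$ full twists. Applying (a) for $m_1,\dots,m_s$ leads to $L_a(\kappa\cup\Phi_0)=L_a(\alpha^0)$. Applying Proposition 4.3 for $c_1,\dots,c_n$ then leads to $L_a(\kappa)$. We obtain an admissible cobordism $\Sigma_A$ with the required multiple points and exactly $N$ poles.

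Identify $A$ with a non-separating annulus in $T$, in such a way that the poles lie over the points of $T\cap V$. Identify a neighborhood of $A$ symplectically with a product. After a small isotopy, $V$ is vertical near these points [G, Lemma 2.3].

The complement $T'$ of $A$ in $T$ is connected, and it maps to an annulus by a map which is a diffeomorphism near the boundary. Pull back the cylinder on $L_a(\kappa)$, using a trivialization of the normal bundle of $T'$. This gives an embedded unbranched multisection over $T'$. The trivializations over $A$ and $T'$ can be chosen to agree at $r=0$, and they then differ by $s$ full twists at $r=1$. So the multisection matches both ends of $\Sigma_A$.

Scale the fibers by $\varepsilon$, apply Lemma 4.1, and continue the poles along $V$. Over $T'$ the sheets are $C^1$-close to $T$. Hence the resulting closed surface is symplectic, and its class is $a[T]+[V]$.

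*Step 3: case (II).* Here we use $b=a+1$ strands and no poles. Let $\beta^i$ be obtained from $\alpha^i$ by raising every part $2a$, except the first, to $2a+1$. Then $\beta^n=\kappa$, and $\beta^0$ consists of $\kappa\cup\Phi_0$, one part $2a$, and $N-1$ parts $2a+1$.

If 2 or more is subtracted from a part, the result is at most $2a-1$, even after smoothing. So only the number 1 is ever subtracted from a deleted part. Hence $R_{c_i}\beta^{i-1}$ is defined, possibly by the short case.

We claim that $R_{c_i}\beta^{i-1}\supset\beta^i$, and that the two differ only in positions where $\beta^{i-1}$ equals $2a+1$. To see this, append $w$ parts $2a+1$ to $\beta^{i-1}$. The result contains $\lambda^{(i-1)}$, has the same $\nu$, and differs from $\lambda^{(i-1)}$ only where it equals $2a+1$. Apply Lemma 2.3(2), and recall that a run involves only equal parts. Removing the appended parts can at most delete the last index of a run, which lowers none of its other terms. This proves the claim with $\alpha^i$ in place of $\beta^i$. The claim itself follows because $R_{c_i}\beta^{i-1}$ has no repeated even part.

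Proposition 4.3 and (b) now give a cobordism from $L_b(\beta^{i-1})$ to $L_b(\beta^i)$. A final application of (b), with $j=a$, turns $L_b(\kappa)$ into $L_a(\kappa)$ together with a split trivial strand. At the other end, comparing profiles shows that $L_b(\beta^0)$ is $L_a(\kappa\cup\Phi_0)$ with an extra strand encircling it $N$ times. After also applying (a) for $m_1,\dots,m_s$, we have an admissible cobordism $\Sigma_A$ with the following ends.

- At $r=1$: the braid $L_a(\kappa)$ with $s$ full twists, encircled $N$ times by an extra strand.
- At $r=0$: the braid $L_a(\kappa)$ and an unlinked extra strand.

This time we identify $A$ with an annulus in $V$ separating the two points of $V\cap W$. Choose a section $f$ of the normal bundle of $V$ with simple poles at these points and $N$ simple positive zeros, all in $A$. We take $T$ to be the graph of $\varepsilon f$, joined to $W$ near the two poles. Choose the product neighborhood of $A$ so that $f$ has winding number 0 at $r=0$, and hence $N$ at $r=1$.

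After a braid isotopy, near both ends of $\Sigma_A$ the extra sheet is $y=0$ and the other $a$ sheets lie in a thin tube around $y=f$. Apply Lemma 4.1. Continue the extra sheet along the two discs of $V\setminus A$, and continue the other sheets over the rest of $T$ as in Step 2. The tube can be narrowed as much as we wish in collars of $\partial A$, with derivatives remaining $O(\varepsilon)$. So the continuation can be taken close enough to $T$ to be symplectic. Since $H_2(A\times D)=0$, the class is again $a[T]+[V]$. This proves part 1.

*Step 4: the components.* In case (II), the last piece of each of our paths lies in one component $\Sigma_V$, by Remark 4.4. This component contains both discs of $V\setminus A$. The parts $2a+1$ lie on the last piece, so $\Sigma_V$ also contains all the branch points coming from (b). In a short case it contains the first piece of $\Gamma^-$ as well. The total class has square zero, so it suffices to treat the other components.

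Let $C$ be any component in case (I), or a component other than $\Sigma_V$ in case (II). We compute its normal Euler number before blowing up. The field $\partial_\varphi$ is transverse to every layer. In case (I) it extends without zeros over the parts of $V$, since their components have square zero. The rest of $C$ is an unbranched multisection, whose normal bundle is the vertical bundle.

At an end of a layer, $\partial_\varphi$ equals $-\partial y/\partial\varphi$ modulo the tangent plane. Its winding number is therefore the rotation number of the projection of the link to $D$. So a portion of $C$ between two of our links contributes the rotation number of its initial link minus that of its final link. The portion over the complement of $A$ contributes zero, since $\partial y/\partial\varphi$ extends over it.

The rotation number of the curve defined by a piece is the signed horizontal displacement of that piece. The one exception is the piece containing the tip, where the two left U-turns add 1.

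Suppose $C$ has $c'$ branches at a given multiple point. The shear (a) lowers the total displacement of its pieces by $c'$. So each of the first $s$ points contributes $c'$. At each of the other points, starting $\Gamma^-$ at $c+1$ rather than $c$ lowers the displacement of the first piece by one more. Such a point therefore contributes
$$c'+\delta-\delta'.$$
Here $\delta=1$ if $C$ contains the first piece, $\delta'=1$ if $C$ contains the tip, and each is 0 otherwise.

By Remark 4.4, the value of $\delta'$ at one point is the value of $\delta$ at the next. This holds cyclically, since the multisection over the complement of $A$ joins first pieces. The normal Euler number of $C$ is thus its total number of branches at the multiple points. Blowing up lowers it by one for each branch. The proper transform is embedded, so it has square zero. ∎

*Proof of Theorem C.* Adjoin multiplicities equal to 1 until $\sum m_i^2=Q$. Apply Proposition 5.1(1), and blow up only the original points. ∎

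**Example 5.2.** For a plane curve of degree 19 with ten 6-fold points, we use case (II) with $V$ a line and $W$ a conic. Then $a=6$, $(c_1,c_2)=(6,1)$ and $\Phi=(12,12,13)$. A fixed point is $\lambda=(2,6,11)$. Indeed $\lambda^*=(2,6,9)$, so $R_6(\lambda\cup\Phi)=(3,6,11)$, and $R_1$ returns this to $\lambda$. The resulting surface has genus 3.

## §6. Rational and ruled manifolds

We begin with connectedness.

**Lemma 6.1.** *In the situation of Proposition 5.1(2), suppose the ambient manifold is rational or ruled. Let $e=a[T]+[V]-\sum m_iE_i$ with $0\le m_i\le a$. If $e\cdot e>0$, or if $e$ is primitive of square zero, then $e$ is represented by a connected embedded symplectic surface in a small blow-up.*

*Proof.* Here $Q=(a[T]+[V])^2$. Ignore the zero multiplicities, adjoin $e\cdot e$ multiplicities equal to 1, and apply Proposition 5.1. In the blow-up at all the points, the total class is primitive. The components have square zero and positive area, and are mutually orthogonal. Since $b^+=1$, their classes are positive multiples of a single primitive class. So there is only one component. The surface remains connected if the added points are not blown up. ∎

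*Proof of Theorem A.* Suppose first that $e\cdot e>0$ or that $e$ is primitive. By [LiL, Lemma 3.2(1)], it suffices to find a connected symplectic representative. For $CP^2$ and $S^2\times S^2$, algebraic curves provide one, up to sign. When $M$ is non-minimal we may take $e$ reduced, by [LiL, Lemma 3.4(1)].

(i) Let $M=(\Sigma_g\times S^2)\#n\overline{CP}^2$ with $g\ge1$ and $n\ge0$. We may take $e=aU+bF-\sum m_iE_i$ with $a\ge0$ and $0\le m_i\le a$. If $a=0$, then $e=\pm F$. Otherwise $b\ge0$, and we apply Lemma 6.1 in case (I), with $T$ a section of square zero and $V$ a union of $b$ fibers.

(ii) Let $M$ be the non-trivial $S^2$-bundle over $\Sigma_g$, with $g\ge1$. It is obtained from $(\Sigma_g\times S^2)\#\overline{CP}^2$ by blowing down $F-E_1$. Up to sign, $e$ corresponds to $aU+bF-aE_1$ with $a\ge0$, and we may assume $a>0$. In the surface constructed in (i), all $a$ sheets pass through the $a$-fold point. The proper transform of the fiber through that point is therefore a symplectic $(-1)$-sphere disjoint from the surface. Blow it down.

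(iii) Let $e=dH-\sum m_iE_i$ be reduced, with $m_i=0$ for $i>n$. We present $M$ as a blow-up of a surface $M_0$, and write the $M_0$-component of $e$ as $-aK_{M_0}+v$. Put $F=H-E_1$ and $h=d-m_1$. Since $m_2+m_3\le h$, we have $m_i\le h/2$ for $i\ge3$. There are three cases.

- If $m_1\le d/3$, take $M_0=CP^2$, $a=\lfloor d/3\rfloor$ and $v=(d-3a)H$.
- If $m_1>d/3$ and $m_2\le h/2$, take $M_0=CP^2\#\overline{CP}^2$, $a=\lfloor h/2\rfloor$ and $v=(h-2a)E_1+(d-3a)F$. Here $d>3h/2$, so $d-3a\ge1$, and $d-3a\ge2$ when $h$ is odd.
- If $m_2>h/2$, blow down $H-E_1-E_2$ and the $E_i$ with $i\ge3$, to get $M_0=S^2\times S^2$. The first of these classes has multiplicity $h-m_2<h/2$. Take $a=\lfloor h/2\rfloor$ and $v=(h-2a)(H-E_2)+(d-m_2-2a)F$. Note that $d-m_2\ge h$.

In each case, the multiplicities of $e$ at the points blown up in $M_0$ lie between 0 and $a$. The class $v$ is of one of two types.

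*First type: $v$ is zero or a positive multiple of $F$.* Take $T$ to be a smooth anticanonical curve and $V$ a union of general fibers, possibly empty. This is case (I).

*Second type: $v$ is the class of a line, a conic, or a section of positive square.* Then $v$ and $-K_{M_0}-v$ are represented by smooth rational curves $V$ and $W$ meeting transversally twice. For a section with $v\cdot v\ge6$, we give $M_0$ the complex structure of the Hirzebruch surface whose negative section has square $4-v\cdot v$, and take that section as $W$. This is case (II).

If $a\ge1$, Lemma 6.1 applies. If $a=0$, then $e=v$ is the class of a smooth rational curve.

Finally, let $e=pf$, with $f$ primitive of square zero and $p\ge2$. By [LiL, Lemma 3.2(3)], $\eta(e)=p(\eta(f)-1)+1$. We have shown that $f$ is represented by a connected surface of genus $\eta(f)$, and its normal bundle is trivial. If $\eta(f)\ge1$, a connected cyclic $p$-fold cover embeds in its neighborhood and has genus $\eta(e)$. If $\eta(f)=0$, tubing $p$ parallel copies gives a sphere. Since $m(e)\ge\max(\eta(e),0)$, the theorem is proved. ∎

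For Theorem B we use two known results.

- Any two symplectic forms on a rational or ruled manifold are deformation equivalent up to diffeomorphism [LLiu].
- Suppose $b^+=1$, a class is represented by a connected embedded $\omega'$-symplectic surface, and $\omega$ is deformation equivalent to $\omega'$ and positive on the class. Then the class is represented by a connected embedded $\omega$-symplectic surface. This is the stability theorem of Dorfmeister, Li and Wu [DLW].

*Proof of Theorem B.* Suppose the surface exists. Then $\omega(e)>0$. Choose a compatible almost complex structure making the surface holomorphic. Each exceptional class $E$ has a stable holomorphic representative. Since the surface is connected and has positive square, positivity of intersections gives $e\cdot E\ge0$.

For the converse, note that the conditions on $e$ are invariant under deformation of $\omega$. By the two results above, we may assume that $\omega$ is Kähler for a standard complex structure. It then suffices to represent $e$ for some deformation equivalent form. The cases $CP^2$ and $S^2\times S^2$ are clear.

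If $M$ is irrational ruled, the conditions give $a>0$ and $0\le m_i\le a$, since $E_i$ and $F-E_i$ are exceptional. So (i) or (ii) applies directly to $e$.

Otherwise take $M$ to be the blow-up of $CP^2$ at very general points. For every blow-down to $CP^2$, the conditions give $d>0$, $m_i\ge0$ and $d\ge m_1+m_2$. If $d<m_1+m_2+m_3$, a quadratic transformation gives another blow-down of the same surface with smaller $d$. So $e$ is reduced for some blow-down, and (iii) applies.

The forms used in (i)–(iii) are obtained from Kähler forms by small blow-ups, and by one blow-down in (ii). They are deformation equivalent to the Kähler forms of $M$, under identifications which respect the chosen bases. This proves the converse. An integral class $[\omega]$ satisfies both conditions, which gives the last assertion. ∎
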